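# On the splitting of McDuff factors and the central charge

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a type III₁ factor $M$ such that $M\otimes M^{op}$ is the tensor product of a full factor and an injective factor, while $M$ is not. The obstruction is a real number, extracted from Jones' quadratic form on Connes' group $\chi(M)$, and it equals the central charge of a conformal net. For II₁ inductive limits of subfactors with spectral gap, we show that Connes' question on McDuff factors with trivial $\chi$ has a positive answer once automorphisms are replaced by bimodules. We also give a non-amenable II₁ factor that equals its bicommutant in its ultrapower.

## 1. Introduction

Call a factor *s-McDuff* if it has the form $Q\otimes S$, with $Q$ full, $S$ injective, and neither of type I. The invariant $\chi(M)=(\mathrm{Ctr}(M)\cap\overline{\mathrm{Int}}(M))/\mathrm{Int}(M)$ of [C75] is trivial for s-McDuff factors of type II₁. Connes asked whether, for McDuff factors, it is the only obstruction to such a splitting. Popa showed in [P10] that it is not, using inductive limits of subfactors with spectral gap. Refinements of $\chi(M)$ include Jones' quadratic form $\kappa$ [J80] and a braided category of finite index bimodules ([P94], [CJP24], [Ch26]). It remains to understand what does make a McDuff factor split.

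Our main result is that no criterion inherited by tensor factors can work in general. To each holomorphic conformal net we associate a McDuff factor $M$ of type III₁ such that **$M\otimes M^{op}$ is s-McDuff but $M$ is not** (Theorem 4.2). What separates the two is an additive real invariant. The part of the modular flow of $M$ that lives on central sequences defines elements $\alpha_t\in\chi(M)$, and
$$\kappa(\alpha_t)=e^{-i\pi c\,t^2/12},$$
where $c$ is the central charge of the net. Thus $c$ is an isomorphism invariant of the single factor $M$. It follows that the tensor factors of s-McDuff factors, taken modulo s-McDuff factors, form a group containing $\mathbb Z$ (Corollary 4.3).

We then turn to the II₁ inductive limits studied in [P10]. For these we characterize the s-McDuff property: **$M$ splits if and only if every centrally trivial bimodule weakly equivalent to $L^2M$ contains $L^2M$**, and if and only if $M$ is a tensor factor of an s-McDuff factor (Theorem 5.3). This is Connes' question with arbitrary bimodules in place of automorphisms. We have not been able to decide it for all II₁ factors. Spectral gap can in fact be entirely absent: Theorem 5.4 gives a non-amenable II₁ factor with $(M'\cap M^\omega)'\cap M^\omega=M$. This equality holds for the hyperfinite II₁ factor $R$ [FGL06], and Popa asked in [P14] whether it forces amenability. We know of no earlier counterexample.

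The idea that $c\neq0$ obstructs tensor factorization and can be read from modular flows comes from physics ([HOW21], [F22]; see [S25] for a rigorous lattice index). Holomorphic nets are invertible in the sense of [DH11]. The closest work is [JST26], where their discretizations are shown to be invertible quasi-local algebras, non-trivial when $3\nmid c$, and non-triviality is announced for all $c\ne0$. In those settings a notion of locality is part of the data. Here we allow arbitrary isomorphisms of factors, and a spectral gap argument recovers locality from central sequences. The partial flips we use come from the solitons of Longo and Xu [LX04].

## 2. Jones' invariant and the central charge of a factor

Apart from ultrapowers, all algebras have separable predual. We write $\otimes$ for the von Neumann tensor product and $R_\infty$ for the injective III₁ factor [H87].

A bounded sequence $(x_n)$ in $M$ is *null* if it tends to $0$ $*$-strongly, and *centralizing* if $\|x_n\psi-\psi x_n\|\to0$ for all $\psi\in M_*$. We use the following standard facts (see [C74]). Centralizing sequences asymptotically commute with every element, multiply null sequences into null sequences, and stay centralizing in $M\otimes S$. Unitaries $u_n$ are centralizing iff $\mathrm{Ad}\,u_n\to\mathrm{id}$. Modular automorphisms belong to $\mathrm{Ctr}(M)$, the group of automorphisms that fix every centralizing sequence up to a null sequence.

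**2.1. Definition.** A normal unital completely positive (u.c.p.) map $\Psi:M\to M$ is *s-trivial* (stably centrally trivial) if $(\Psi\otimes\mathrm{id})(x_n)-x_n$ is null for every factor $S$ and every centralizing sequence $(x_n)$ in $M\otimes S$.

**2.2. Lemma.** (a) *Inner automorphisms are s-trivial, and so are compositions and tensor products of s-trivial maps.*

(b) *If $\Psi$ is s-trivial and $\theta\in\mathrm{Aut}(M)$ satisfies $\theta\circ\Psi=\Psi$, then $\theta$ is s-trivial.*

(c) *If $B\subset M$ is a type I factor with matrix units $e_{ij}$, then $\Psi_B(x)=\sum_ie_{i1}xe_{1i}$ is an s-trivial map into $B'\cap M$.*

*Proof.* Normal u.c.p. maps preserve null sequences, by the Schwarz inequality. This gives (a) and (b). For (c), suppressing $\otimes\,\mathrm{id}$, we have $(\Psi_B(x_n)-x_n)e_{jj}=[e_{j1},x_n]e_{1j}\to0$ for every $j$. The same holds for $x_n^*$. □

Fix a faithful normal state $\varphi$, with modular group $\sigma$ and canonical vector $\xi_\varphi$ in the standard form. For $\theta\in\mathrm{Aut}(M)$, let $D_t(\theta)=(D\varphi\circ\theta^{-1}:D\varphi)_t$. Then
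$$\theta\sigma_t\theta^{-1}=\mathrm{Ad}D_t(\theta)\circ\sigma_t,\qquad D_t(\theta\theta')=\theta(D_t(\theta'))D_t(\theta),\qquad D_t(\mathrm{Ad}\,w)=w\sigma_t(w^*).\tag{2.1}$$

**2.3. Lemma.** *For every $t$ there is a constant $C$ such that, if $\psi=\varphi\circ\theta^{-1}$ and $\eta$ is any vector implementing $\psi$, then*
$$|1-\varphi(D_t(\theta))|\le C\min\{\|\psi-\varphi\|,\ \|\eta-\xi_\varphi\|^2\}.$$

*Proof.* Put $\delta=1-\langle\xi_\psi,\xi_\varphi\rangle$, and let $\nu$ be the spectral measure of $\Delta_{\psi,\varphi}^{1/2}$ at $\xi_\varphi$. Then
$$\varphi(D_t(\theta))=\int r^{2it}d\nu,\qquad\int(r-1)\,d\nu=-\delta,\qquad\int(r-1)^2d\nu=2\delta.$$
Since $|r^{2it}-1-2it(r-1)|\le C_t(r-1)^2$ for all $r>0$, we get $|1-\varphi(D_t(\theta))|\le C\delta$.

The Powers–Størmer inequality gives $2\delta\le\|\psi-\varphi\|$. For the other bound, write $\eta=\psi^{1/2}v$ in Haagerup's $L^2$-space, with $v\in M$ a contraction. By Hölder's inequality,
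$$|\langle\eta,\xi_\varphi\rangle|^2=|\mathrm{tr}(\varphi^{1/4}\psi^{1/4}\cdot\psi^{1/4}v\varphi^{1/4})|^2\le\|\varphi^{1/4}\psi^{1/4}\|_2^2=1-\delta.$$
Hence $\delta\le1-|\langle\eta,\xi_\varphi\rangle|^2\le\|\eta-\xi_\varphi\|^2$. □

Let $\alpha=\lim\mathrm{Ad}\,w_n$ be centrally trivial. Following [J80], we write $\kappa(\alpha)=\lambda$ if $w_n^*\alpha(w_n)\to\lambda1$ strongly. This condition does not depend on $(w_n)$. Indeed, any other choice is $w_nz_n$ with $(z_n)$ centralizing, and $z_n^*w_n^*\alpha(w_n)\alpha(z_n)\to\lambda$. It is also unchanged when $\alpha$ is replaced by $\mathrm{Ad}\,u\circ\alpha$, because
$$(uw_n)^*\,u\alpha(uw_n)u^*=(w_n^*\alpha(u)w_n)\,(w_n^*\alpha(w_n))\,u^*\longrightarrow\lambda.$$

**2.4. Definition.** A factor $M$ *has central charge* $c\in\mathbb R$ if for every $t\in\mathbb R$ there is $\alpha\in\overline{\mathrm{Int}}(M)$ such that $\sigma_t^{-1}\alpha$ is s-trivial and $\kappa(\alpha)=e^{-i\pi ct^2/12}$.

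Such an $\alpha$ is centrally trivial, and the definition does not depend on $\varphi$. To compute with it we need the following results.

- ([HMV19], Theorem A and Corollary B.) If $Q$ is full, every centralizing sequence of $Q\otimes S$ lies in $1\otimes S$ up to a null sequence, and $\mathrm{Out}(Q)\times\mathrm{Out}(S)\to\mathrm{Out}(Q\otimes S)$ is a homeomorphism onto its range. The tensor product of two full factors is full.
- ([HMV19], Theorem E.) If $Q$ is full, the decomposition $Q\otimes R_\infty$ is unique up to unitary conjugacy, after both factors are tensored with $\mathcal B(\ell^2)$.
- ([KST92], Theorem 1.) Every automorphism of $R_\infty$ is approximately inner. The centrally trivial ones are the inner perturbations of the $\sigma_s$.

**2.5. Proposition.** 1° *If $M_1,M_2$ have central charges $c_1,c_2$, then $M_1\otimes M_2$ has central charge $c_1+c_2$, and $M_1^{op}$ has central charge $-c_1$.*

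2° *Full factors and $R_\infty$ have central charge $0$.*

3° *Let $Q$ be full and let $\alpha\in\mathrm{Aut}(Q\otimes R_\infty)$ be approximately inner and centrally trivial. Then $\kappa(\alpha)=1$. If $\alpha$ is s-trivial, it is inner.*

4° *An s-McDuff factor cannot have a non-zero central charge. If $M\otimes M^{op}$ is s-McDuff, then $M$ has at most one central charge.*

*Proof.* 1° For the first assertion, take tensor products of the automorphisms and of the unitaries. The modular group of $M_1^{op}$ is $(\sigma_{-t})$. If $\alpha=\lim\mathrm{Ad}\,w_n$ on $M_1$, then on $M_1^{op}$ it is implemented by the $w_n^*$, and its invariant is $\lim\alpha(w_n^*)w_n=\overline{\kappa(\alpha)}$.

2° For a full factor take $\alpha=\mathrm{id}$; its modular automorphisms are s-trivial by the first quoted result. For $R_\infty$ take $\alpha=\sigma_t=\lim\mathrm{Ad}\,w_n$. Then $\varphi\circ\mathrm{Ad}\,w_n\to\varphi$ in norm, so $w_n^*\sigma_t(w_n)=D_t(\mathrm{Ad}\,w_n^*)\to1$ by Lemma 2.3.

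3° By 2.2(c), the hypotheses and conclusions are unaffected by tensoring with $\mathcal B(\ell^2)$. By uniqueness of the decomposition, we may therefore assume that $\alpha=\alpha_1\otimes\alpha_2$, after an inner perturbation. The class of $\alpha_1$ lies in the closure of the identity in $\mathrm{Out}(Q)$, which is Hausdorff, so $\alpha_1$ is inner. Also, $\alpha_2$ is centrally trivial. So we may assume $\alpha=\mathrm{id}\otimes\sigma_s$, and then $\kappa(\alpha)=1$ by the proof of 2°.

If $\alpha$ is s-trivial, then $\sigma_s\otimes\mathrm{id}$ is centrally trivial on $R_\infty\otimes R_\infty\simeq R_\infty$. It is thus an inner perturbation of some $\sigma_r\otimes\sigma_r$. Hence $\sigma_r$ and $\sigma_{s-r}$ are inner, which forces $s=r=0$.

4° If $Q\otimes S$ is s-McDuff with central charge $c$, then $Q\otimes S\otimes R_\infty\simeq Q\otimes R_\infty$ also has central charge $c$. By 3°, $e^{-i\pi ct^2/12}=1$ for all $t$, so $c=0$. If $M$ has central charges $c$ and $c'$, then $M\otimes M^{op}$ has central charge $c-c'$. □

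## 3. Conformal nets and half of the modular flow

Let $\mathcal A$ be a diffeomorphism covariant local conformal net on $S^1=\mathbb R\cup\{\infty\}$, acting on a separable Hilbert space $\mathcal H$ with vacuum $\Omega$. We assume it is *holomorphic*, that is, completely rational with $\mu$-index $1$ [KLM01]. The net of the lattice $E_8$ is an example, with central charge $c=8$ [DX06]. We use the following properties ([GF93], [KLM01], [FH05]).

**(N1)** Each $\mathcal A(I)$ is isomorphic to $R_\infty$, and $\mathcal A(I)'=\mathcal A(I')$, where $I'$ is the complementary interval. The two halves of an interval generate its algebra. If $\bar I\subset J$, there is a type I factor between $\mathcal A(I)$ and $\mathcal A(J)$; so intervals with disjoint closures generate a tensor product. If four points cut $S^1$ into consecutive intervals $I_1,\dots,I_4$, then $(\mathcal A(I_1)\vee\mathcal A(I_3))'=\mathcal A(I_2)\vee\mathcal A(I_4)$.

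**(N2)** A projective representation $U$ of $\mathrm{Diff}_+(S^1)$ satisfies $U(g)\mathcal A(I)U(g)^*=\mathcal A(gI)$, and $U(g)\in\mathcal A(I')$ when $g$ is the identity on $I$. So the restriction of $\mathrm{Ad}\,U(g)$ to $\mathcal A(I)$ depends only on $g|_I$.

**(N3)** The vacuum is cyclic and separating for $X=\mathcal A((0,\infty))$. The modular automorphism $\sigma_t$ of the vacuum state $\varphi$ on $X$ is induced by $x\mapsto e^{-2\pi t}x$. The reflection $x\mapsto1/x$ is implemented by an antiunitary.

**(N4)** For real $v\in C_c^\infty(\mathbb R)$, the stress-energy operator $\Theta(v)$ is self-adjoint, and $e^{is\Theta(v)}$ implements the flow of $v\,\partial_x$. For a compactly supported diffeomorphism $h$ of $\mathbb R$, the vector $U(h)^*\Omega$ is in the domain of $\Theta(v)$, and
$$\langle\Theta(v)U(h)^*\Omega,U(h)^*\Omega\rangle=-\frac c{24\pi}\int v(x)\{h,x\}\,dx,$$
where $\{h,x\}$ is the Schwarzian derivative.

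We use the coordinate $u=\log x$ and write $X(a,b)=\mathcal A((e^a,e^b))$ for $-\infty\le a<b\le\infty$. Thus $\sigma_t$ translates by $-2\pi t$, and $\bigcup_nX(-n,n)$ is dense in $X$. By (N1),
$$X(a,\infty)'\cap X=X(-\infty,a),\qquad X(a,b)'\cap X=X(-\infty,a)\vee X(b,\infty),\tag{3.1}$$
and $X(-\infty,a)'\cap X=X(a,\infty)$. By (N3), there is an anti-automorphism of $X$ taking each $X(a,b)$ onto $X(-b,-a)$.

**3.1. Lemma** (cf. [LX04]). *For real $a<b$ there is $\beta\in\mathrm{Aut}(X\otimes X)$ which is the identity on $X(-\infty,a)^{\otimes2}$ and the flip on $X(b,\infty)^{\otimes2}$.*

*Proof.* Let $I=(0,\infty)$ and $J=S^1\setminus[e^a,e^b]$. Then $I'\subset J$, and $I\cap J$ consists of the two ends of $I$. Under the connected double covering $S^1\to S^1$, each of $I,J$ has two lifts, with disjoint closures. By (N1) and (N2), these lifts define faithful normal representations $\pi_I$ of $\mathcal A(I)^{\otimes2}$ and $\pi_J$ of $\mathcal A(J)^{\otimes2}$ on $\mathcal H$. Number the lifts so that $\pi_I=\pi_J$ on the left end of $I$. Since the covering is connected, $\pi_I=\pi_J\circ\mathrm{flip}$ on the right end.

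As $\mathcal A(J)^{\otimes2}$ is a type III factor, there is a unitary $W:\mathcal H\to\mathcal H\otimes\mathcal H$ with $\mathrm{Ad}\,W\circ\pi_J=\mathrm{id}$. The four lifts of $I$ and $I'$ alternate around the circle, so (N1) gives $\pi_I(\mathcal A(I)^{\otimes2})=\pi_J(\mathcal A(I')^{\otimes2})'$. Hence $\beta=\mathrm{Ad}\,W\circ\pi_I$ maps $X\otimes X$ onto $(\mathcal A(I')^{\otimes2})'=X\otimes X$, and it acts as required on the two ends. □

A diffeomorphism of the $u$-line which is a translation near each end extends smoothly to $S^1$, so it induces an automorphism of $X$. Fix a smooth real function $f$ with $f=1$ on $(-\infty,-2]$ and $f=0$ on $[-1,\infty)$. Let $g_s$ and $g_s^+$ be the flows of $f(u)\partial_u$ and $f(-u)\partial_u$. Denote by $\alpha_t$ and $\rho_t$ the automorphisms induced by $g_{-2\pi t}$ and $g^+_{-2\pi t}$. These two flows commute. They agree with $\sigma_t$ near the left and the right end, respectively.

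Fix $t$, and put $h=\tau\circ g_{2\pi t}\circ g^+_{2\pi t}$, where $\tau$ is translation by $-2\pi t$. Then $h$ has compact support in the $u$-line. So $y=U(h)$ lies in some $X(-N,N)$, and
$$\sigma_t=\mathrm{Ad}\,y\circ\alpha_t\circ\rho_t.\tag{3.2}$$

**3.2. Lemma.** *For all $r\in\mathbb R$ we have $\alpha_r(y)y^*=e^{-i\pi crt/12}D_t(\alpha_r)$.*

*Proof.* By (2.1) and (3.2), both $\alpha_r(y)y^*$ and $D_t(\alpha_r)$ implement $\alpha_r\sigma_t\alpha_r^{-1}\sigma_t^{-1}$. So $\alpha_r(y)y^*=\lambda(r)D_t(\alpha_r)$ for a scalar $\lambda(r)$. Both unitaries are $\alpha$-cocycles in $r$, so $\lambda$ is a character of $\mathbb R$.

Choose a real $v\in C_c^\infty(\mathbb R)$ with $v(x)=xf(\log x)$ for $x>0$. Then $\alpha_r=\mathrm{Ad}\,e^{-2\pi ir\Theta(v)}$ on $X$. The state $\varphi\circ\alpha_r^{-1}$ is implemented by $e^{-2\pi ir\Theta(v)}\Omega=\Omega+O(r)$. By Lemma 2.3, $\varphi(D_t(\alpha_r))=1+O(r^2)$. Therefore
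$$\lambda(r)=\langle ye^{2\pi ir\Theta(v)}y^*\Omega,\ e^{2\pi ir\Theta(v)}\Omega\rangle+O(r^2).$$
Applying (N4) to $h$ and to the identity, we see that $\lambda$ is differentiable at $0$, with
$$\lambda'(0)=2\pi i\,\langle\Theta(v)y^*\Omega,y^*\Omega\rangle=-\frac{ic}{12}\int_0^\infty v(x)\{h,x\}\,dx.$$

We compute the integral in the coordinate $x$. On the support of $v$ in $(0,\infty)$, the map $h$ is $g_{2\pi t}$ followed by a dilation, so $\{h,x\}=\{g_{2\pi t},x\}$. Put $j(s)=\int_0^\infty v(x)\{g_s,x\}\,dx$. The chain rule for the Schwarzian and the identity $v\circ g_s=g_s'\,v$ give $j(s+s')=j(s)+j(s')$. Moreover,
$$j'(0)=\int_0^\infty vv'''\,dx=\Big[vv''-\tfrac12(v')^2\Big]_0^\infty=\tfrac12.$$
Thus $j(2\pi t)=\pi t$ and $\lambda'(0)=-i\pi ct/12$. □

**3.3. Lemma.** *There are unitaries $w_n\in X(-\infty,-1)$ such that $\theta_n=\mathrm{Ad}\,w_n^*\circ\alpha_t$ is the identity on $X(-n,\infty)$ and $\|\varphi\circ\theta_n^{-1}-\varphi\|\to0$. They satisfy $w_n^*\alpha_t(w_n)\to e^{-i\pi ct^2/12}$ strongly.*

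*Proof.* Write $\alpha=\alpha_t$. The unitary orbit of any faithful normal state of a III₁ factor is norm dense in the normal states [CS78]. Together with Kaplansky's theorem, this gives a unitary $z$ in some $X(-k,k)$ with $\|\varphi\circ(\mathrm{Ad}\,z\circ\alpha)^{-1}-\varphi\|<1/n$. Put
$$\theta_n=\sigma_s\circ\mathrm{Ad}\,z\circ\alpha\circ\sigma_{-s},$$
with $s>0$ large. Then $\|\varphi\circ\theta_n^{-1}-\varphi\|<1/n$, and $\theta_n$ is the identity on $X(-n,\infty)$. The diffeomorphism inducing $\alpha\circ(\sigma_s\alpha\sigma_{-s})^{-1}$ is the identity near $-\infty$ and on $[-1,\infty)$. So this automorphism is implemented by a unitary of $X(-\infty,-1)$. That algebra also contains $\sigma_s(z)$. Hence $\alpha=\mathrm{Ad}\,w_n\circ\theta_n$ with $w_n\in X(-\infty,-1)$.

Now let $n$ be large, and write $w=w_n$, $D=D_t(\theta_n)$ and $\lambda=e^{-i\pi ct^2/12}$. Both $\theta_n$ and $\mathrm{Ad}\,D=\theta_n\sigma_t\theta_n^{-1}\sigma_t^{-1}$ fix $y$. In particular, $\alpha(y)=wyw^*$. Since $\rho_t(w)=w$, (3.2) gives $\sigma_t(w)=y\alpha(w)y^*$. By (2.1), $D_t(\alpha)=wD\sigma_t(w^*)$. Lemma 3.2 with $r=t$ therefore reads
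$$wyw^*y^*=\lambda\,wD\,y\,\alpha(w^*)\,y^*.$$
As $D$ commutes with $y$, this simplifies to $w^*\alpha(w)=\lambda D$. Finally, $D_t(\theta_n)\to1$ strongly by Lemma 2.3. □

## 4. Tensor factors of s-McDuff factors

We now enlarge $X$ so as to destroy the central sequences at its right end and keep those at its left end. Let
$$(P,\varphi_P)=\bigotimes_{g\in\mathbb F_2}(X,\varphi),$$
and let $X_e\subset P$ be the copy of $X$ at the identity of $\mathbb F_2$. The free group $G=\mathbb F_2*\langle\gamma\rangle$ acts on $X\otimes P$ as follows.

- $\mathbb F_2$ acts trivially on $X$ and by the Bernoulli shift on $P$.
- $\gamma$ acts on $X\otimes X_e$ by the automorphism of Lemma 3.1 with $(a,b)=(1,2)$, and trivially on the other tensor factors.

Put $M_0=(X\otimes P)\rtimes G$, with canonical unitaries $u_g$. Let $E:M_0\to X$ be the canonical expectation onto $X\otimes P$ followed by $\mathrm{id}\otimes\varphi_P$, and let $\Phi=\varphi\circ E$. The modular group of $\Phi$ extends $\sigma$, and we denote it by the same letter. Note that
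$$X(-\infty,1)\ \text{ commutes with }P\text{ and with all }u_g.\tag{4.1}$$

**4.1. Lemma.** *$M_0$ is a non-injective factor. For every $N\ge2$ there is an s-trivial map $\Psi_N:M_0\to X(-\infty,-N)$.*

*Proof.* The unitaries $u_g$, $g\in\mathbb F_2$, lie in the centralizer of $\Phi$. Thus $L(\mathbb F_2)$ is the range of a normal expectation, and $M_0$ is not injective.

Conjugation by these unitaries defines a representation of $\mathbb F_2$ on $L^2(M_0,\Phi)\ominus L^2(X)$. On $L^2(X)\otimes(L^2(P)\ominus\mathbb C)$ it is a multiple of the regular representation. It permutes the remaining summands $\overline{u_h(X\otimes P)\xi_\Phi}$, $h\ne e$, with cyclic stabilizers, because centralizers in $G$ are cyclic. So it is weakly contained in the regular representation, and all its multiples have a common spectral gap. If $g_1,g_2$ generate $\mathbb F_2$, then for any factor $S$ with a faithful normal state $\psi$ and all $x\in M_0\otimes S$,
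$$\|x-(E\otimes\mathrm{id})(x)\|_{\Phi\otimes\psi}\le C\sum_{i=1,2}\|u_{g_i}xu_{g_i}^*-x\|_{\Phi\otimes\psi}.$$
Applied to $x$ and $x^*$, this shows that $E$ is s-trivial. It also shows that the center of $M_0$ lies in $X$, so $M_0$ is a factor.

Choose a type I factor $X(-N,N)\subset B\subset X$, and set
$$\Psi_N=E\circ\mathrm{Ad}\,u_\gamma\circ\Psi_B\circ E.$$
This map is s-trivial by Lemma 2.2. By (3.1), $\Psi_B(X)\subset X(-\infty,-N)\vee X(N,\infty)$. For $x_-\in X(-\infty,-N)$ and $x_+\in X(N,\infty)$, we have $\gamma(x_-x_+\otimes1)=x_-\otimes x_+\in X\otimes X_e$, which $E$ sends to $\varphi(x_+)x_-$. By normality, $\Psi_N$ takes values in $X(-\infty,-N)$. □

**4.2. Theorem.** *Let $\mathcal A$ be a holomorphic conformal net with central charge $c>0$. The McDuff factor $M=M_0\otimes R_\infty$, of type III₁, has the following properties.*

(i) *$M\otimes M^{op}\simeq Q\otimes R_\infty$, with $Q$ full and not of type I.*

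(ii) *Every approximately inner s-trivial automorphism of $M$ is inner.*

(iii) *$M$ has central charge $c$, and no other. In particular, $M$ is not s-McDuff.*

*Proof.* (i) Identify $X^{op}$ with $X$ by the reflection $u\mapsto-u$, so that $X\otimes X\subset M_0\otimes M_0^{op}$. Let $\mathcal S$ be the set consisting of the two copies of $P$ and the two families of group unitaries. By (4.1), $\mathcal S$ commutes with $X(-\infty,1)\otimes X(-1,\infty)$.

Take $\beta$ as in Lemma 3.1 with $(a,b)=(-1,1)$, and put $Y=\beta(X\otimes1)\simeq R_\infty$. Then $Y$ contains $X(-\infty,-1)\otimes X(1,\infty)$. It commutes with $\beta(1\otimes X)$, which contains $X(1,\infty)\otimes X(-\infty,-1)$. By (3.1),
$$X(-\infty,-1)\otimes X(1,\infty)\ \subset\ Y\ \subset\ X(-\infty,1)\otimes X(-1,\infty).\tag{4.2}$$
So $Q=Y'\cap(M_0\otimes M_0^{op})$ contains both $\mathcal S$ and $\beta(1\otimes X)$. Hence $Y$ and $Q$ generate $M_0\otimes M_0^{op}$. Since $Y$ is a tensor factor of $X\otimes X$, there is a faithful normal expectation onto $Y$. As $Y$ is a factor, it follows that $M_0\otimes M_0^{op}=Y\otimes Q$.

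The map $\Psi=\Psi_2\otimes\Psi_2^{op}$ is s-trivial, and its range lies in $Y$ by (4.2). If $(q_n)$ is centralizing in $Q$, then $\Psi(q_n)-q_n$ is null. Slicing by a normal state of $Y$, we see that $(q_n)$ is scalar up to a null sequence. Thus $Q$ is full. It is not of type I, because $M_0$ is not injective. Tensoring with $R_\infty\otimes R_\infty^{op}$ gives (i).

(ii) If $\theta$ is such an automorphism, then $\theta\otimes\mathrm{id}$ is inner on $M\otimes M^{op}$, by (i) and 2.5.3°. Hence $\theta$ is inner.

(iii) We first check that $\alpha_t\otimes\mathrm{id}$ commutes with $\gamma$ on $X\otimes X_e$. This algebra is generated by $X(-\infty,0)^{\otimes2}$ and $X(0,\infty)^{\otimes2}$, which are each other's relative commutants. The automorphism $\gamma$ fixes the first pointwise, so it preserves the second. The automorphism $\alpha_t\otimes\mathrm{id}$ fixes the second pointwise, so it preserves the first. Hence they commute. Consequently $\alpha_t$ extends to an automorphism of $M_0$ fixing $P$ and all $u_g$.

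For large $N$, the automorphism $\sigma_t^{-1}\alpha_t$ is the identity on $X(-\infty,-N)$. By Lemmas 4.1 and 2.2(b), it is s-trivial.

Let $w_n$ be given by Lemma 3.3. By (4.1), the automorphism $\theta_n=\mathrm{Ad}\,w_n^*\circ\alpha_t$ of $M_0$ fixes $P$ and all $u_g$. So it commutes with $E$, and $\|\Phi\circ\theta_n^{-1}-\Phi\|\to0$. Also, each element $x$ of the $*$-algebra generated by $\bigcup_kX(-k,\infty)$, $P$ and the $u_g$ is fixed by $\theta_n$ for large $n$. The corresponding functionals $x\Phi$ are dense in the predual, so $\theta_n\to\mathrm{id}$. Thus $\alpha_t=\lim\mathrm{Ad}\,w_n$ in $\mathrm{Aut}(M_0)$, and Lemma 3.3 gives $\kappa(\alpha_t)=e^{-i\pi ct^2/12}$.

So $M_0$ has central charge $c$, and by 2.5.1° and 2.5.2° so does $M$. The remaining assertions follow from (i) and 2.5.4°. □

Consider the factors $L$ for which some $L\otimes L'$ is s-McDuff. Identify $L_1$ with $L_2$ when $L_1\otimes S_1\simeq L_2\otimes S_2$ for some s-McDuff factors $S_1,S_2$. The classes form an abelian group under $\otimes$.

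**4.3. Corollary.** *The factor $M$ associated with the $E_8$ net has infinite order in this group, and its inverse is $M^{op}$. Factors associated with holomorphic nets of distinct central charges have distinct classes.*

*Proof.* Suppose $L=M^{\otimes n}\otimes S_1\simeq M^{\otimes m}\otimes S_2$, with $S_1,S_2$ s-McDuff. After tensoring with $R_\infty$, we may assume that $S_1$ and $S_2$ have central charge $0$. Then $L$ has central charges $8n$ and $8m$, and $L\otimes L^{op}$ is s-McDuff. By 2.5.4°, $n=m$. The last assertion is proved in the same way. □

## 5. The II₁ case and Connes' question for bimodules

In this section $M$ is a II₁ factor, $\omega$ is a free ultrafilter on $\mathbb N$, and $M_\omega=M'\cap M^\omega$. As in [P10], a subfactor $N\subset M$ has *spectral gap* if there are $u_1,\dots,u_k\in\mathcal U(N)$ and $C>0$ such that
$$\|x-E_{N'\cap M}(x)\|_2\le C\sum_i\|[x,u_i]\|_2\qquad\text{for all }x\in M.$$
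This inequality persists in $M\otimes S$ for any finite factor $S$. So central sequences of $M\otimes S$ lie asymptotically in $(N'\cap M)\otimes S$.

**5.1. Definition.** A vector $\xi$ in a Hilbert $M$-bimodule $\mathcal H$ is *centrally trivial* if $\|x_n\xi-\xi x_n\|\to0$ for every central sequence $(x_n)$ of $M$. These vectors form a closed sub-bimodule, and we call $\mathcal H$ centrally trivial if this sub-bimodule is all of $\mathcal H$.

We write $\mathcal H\prec\mathcal K$ for weak containment, and $\mathcal H\sim\mathcal K$ when it holds in both directions. Both relations are preserved by tensoring with the trivial bimodule of another factor (see [AP] for background). By [C76, Theorem 3.1], an automorphism $\theta$ defines an element of $\chi(M)$ exactly when its bimodule is centrally trivial and weakly equivalent to $L^2M$.

**5.2. Lemma.** (a) *If $C_n\subset M$ are subalgebras such that every sequence $u_n\in\mathcal U(C_n)$ is central, then each centrally trivial vector is a limit of $C_n$-central vectors.*

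(b) *A centrally trivial $R$-bimodule is of the form $\mathcal K\otimes L^2R$, where $\mathcal K$ is its space of central vectors.*

*Proof.* (a) We have $\sup_{u\in\mathcal U(C_n)}\|u\xi u^*-\xi\|\to0$. Take the vector of least norm in the closed convex hull of the $u\xi u^*$.

(b) Write $R$ as an increasing limit of matrix algebras $B_n$, and apply (a) to $C_n=B_n'\cap R$. If $\xi$ is $C_n$-central and $e_{ij}$ are matrix units of $B_n$, then $\xi_{ij}=\sum_le_{li}\xi e_{jl}$ is $R$-central and $\xi=\sum_{i,j}e_{ij}\xi_{ij}$. So $\mathcal K$ generates the bimodule. Finally, $\langle x\eta,\eta'\rangle=\tau(x)\langle\eta,\eta'\rangle$ for $\eta,\eta'\in\mathcal K$ and $x\in R$. □

The hypotheses of the next theorem are those of [P10, Corollary 2.7]. They hold for infinite tensor products of full II₁ factors, and for enveloping algebras of non-Gamma subfactors of finite depth.

**5.3. Theorem.** *Let the McDuff II₁ factor $M$ be an inductive limit of II₁ subfactors $N_n\nearrow M$ with spectral gap, such that each $C_n=N_n'\cap M$ is a factor. The following are equivalent.*

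(a) *$M$ is s-McDuff.*

(b) *Every centrally trivial $M$-bimodule that is weakly equivalent to $L^2M$ contains $L^2M$.*

(c) *$M\otimes S$ is s-McDuff for some II₁ factor $S$.*

*Proof.* (a)⇒(c) is clear.

(c)⇒(b). Let $\mathcal H\sim L^2M$ be centrally trivial. By 5.2(a), the vectors that are $C_n$-central for some $n$ are dense in $\mathcal H$. By spectral gap, $\tilde{\mathcal H}=\mathcal H\otimes L^2S$ is then centrally trivial over $M\otimes S=Q\otimes R$, where $Q$ is full. By 5.2(b), $\tilde{\mathcal H}=\mathcal K\otimes L^2R$ for a $Q$-bimodule $\mathcal K$.

Since $\tilde{\mathcal H}\sim L^2(Q\otimes R)$, we have $\mathcal K\sim L^2Q$. So $\mathcal K$ carries a faithful representation of $C^*(Q,JQJ)$. This algebra contains the projection onto $\mathbb C1\subset L^2Q$ [C76, Theorem 2.1], and the range of that projection in $\mathcal K$ consists of $Q$-central vectors. Hence $\tilde{\mathcal H}$ has a non-zero central vector. As an $M$-bimodule, $\tilde{\mathcal H}$ is a multiple of $\mathcal H$. Thus $\mathcal H$ has a non-zero central vector, which generates a copy of $L^2M$.

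(b)⇒(a). Put $\mathcal M=M\vee M_\omega\simeq M\otimes M_\omega$. Let $\mathcal K$ be the $M$-bimodule of centrally trivial vectors in $L^2(M^\omega)\ominus L^2(\mathcal M)$. Then $\mathcal K\prec L^2M$, and $\mathcal K$ has no non-zero central vector. By (b), $L^2M\not\prec\mathcal K$.

We claim that, for some $n$, $\mathcal K$ has no non-zero $N_n$-central vector. Suppose instead that there is an $N_n$-central unit vector $\xi_n$ for each $n$. The states on $M$ given by the left and right actions on $\xi_n$ have densities in $L^1(C_n)$. The vectors $u\xi_nv$, with $u,v\in\mathcal U(C_n)$, are again $N_n$-central. Since $C_n$ is a factor, a suitable weighted direct sum of them is an $N_n$-central unit vector $\eta_n\in\mathcal K^{\oplus\infty}$ whose left and right states are within $1/n$ of $\tau$ in norm. Then $\|y\eta_n-\eta_ny\|\to0$ and $\langle x\eta_ny,\eta_n\rangle\to\tau(xy)$ for all $x,y\in M$. This gives $L^2M\prec\mathcal K$, a contradiction.

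Fix such an $n$. Let $m\ge n$ and $z\in(N_n\vee C_m)'\cap M^\omega$. Central sequences of $M$ lie asymptotically in $C_m$, so $z$ is a centrally trivial vector. Therefore $z-E_{\mathcal M}(z)$ is an $N_n$-central vector of $\mathcal K$, and it vanishes. With $L_m=C_m'\cap C_n$, we obtain
$$(N_n\vee C_m)'\cap M^\omega\subset L_m\otimes M_\omega.\tag{5.1}$$
For $m=n$, this says that $C_n'\cap C_n^\omega\subset M_\omega$.

For general $m$, (5.1) gives $L_m^\omega\subset L_m\vee M_\omega$. Now $M_\omega\subset C_m^\omega$, and $C_m$ is a factor commuting with $L_m$. So $E_{L_m^\omega}(ab)=\tau(b)a$ for $a\in L_m$ and $b\in M_\omega$. It follows that $L_m^\omega=L_m$, so $L_m$ is atomic. The $L_m$ increase, and they generate $C_n$ because $E_{N_m}(C_n)\subset L_m$. Hence $C_n$ is hyperfinite. It is infinite dimensional, since $M$ is McDuff and $M_\omega\subset C_n^\omega$. Thus $C_n\simeq R$.

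Central sequences of $C_n$ are central in $M$, so $L^2M$ is a centrally trivial $C_n$-bimodule. By 5.2(b), $M=Q\otimes C_n$ with $Q=C_n'\cap M\supset N_n$. Finally, $Q'\cap Q^\omega\subset M_\omega\cap Q^\omega\subset C_n^\omega\cap Q^\omega=\mathbb C$, so $Q$ is full. □

We end with a non-amenable factor to which no argument of this kind can apply.

**5.4. Theorem.** *There is a non-amenable separable II₁ factor $M$ with $(M'\cap M^\omega)'\cap M^\omega=M$. It is McDuff and has no II₁ subfactor with spectral gap.*

*Proof.* Let $K=L^2_{\mathbb R}(\{0,1\}^{\mathbb N})$, and let $p_k$ be the projection onto the space $K_k$ of functions of the first $k$ digits. Let $\mathcal G_k$ be the group of signed permutations of $\{0,1\}^k$, acting on $K$ through those digits, and put $\mathcal G=\bigcup_k\mathcal G_k$. Let $\Gamma(K)\simeq L(\mathbb F_\infty)$ be the free Gaussian factor [VDN92], and set
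$$M=\Gamma(K)\rtimes\mathcal G.$$
Then $L^2M=\mathcal F(K)\otimes\ell^2\mathcal G$, where $\mathcal F$ denotes the full Fock space. On this space $\mathrm{Ad}\,u_g$ acts as $\mathcal F(g)$ tensored with conjugation by $g$. For $0\le r<1$, the operator $T_{k,r}=\mathcal F(rp_k)\otimes1_{\mathcal G_k}$ is compact. Also $T_{k,r}\to1$ strongly as $k\to\infty$ and $r\to1$.

Fix $k$ and $r$, and let $d=2^m$. Let $g=\pi s$ be a random signed permutation of the $d$ values of the digits $k+1,\dots,k+m$. Here $\pi$ is uniform in the symmetric group $S_d$, and $s$ consists of independent signs of mean $r$, independent of $\pi$. We claim that
$$\mathbb E(\mathrm{Ad}\,u_g)\longrightarrow T_{k,r}\quad\text{weakly on }L^2M,\text{ as }m\to\infty.\tag{5.2}$$

For $\xi,\eta\in K_l$, the random variable $\langle g\xi,\eta\rangle$ has mean $r\langle p_k\xi,\eta\rangle$ once $k+m\ge l$, and variance $O(1/d)$. So the matrix coefficients of $\mathcal F(g)$ converge in probability to those of $\mathcal F(rp_k)$. The element $g$ commutes with $\mathcal G_k$.

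Now let $h\in\mathcal G_{k+m}\setminus\mathcal G_k$, with $d\ge5$. Then $shs^{-1}\notin\mathcal G_k$. A signed permutation matrix commuting with the alternating group $A_d$ has $d\times d$ blocks that are constant on and off the diagonal, so it belongs to $\mathcal G_k$. Thus the centralizer of $shs^{-1}$ in $S_d$ does not contain $A_d$, and has index at least $d$. Hence $\mathbb P(ghg^{-1}=h')\le1/d$ for every $h'$. This proves (5.2).

By (5.2), a central element of $M$ is fixed by $T_{0,0}$, so it is a combination of $1$ and $u_{-1}$. Since $u_{-1}$ anticommutes with the semicircular generators, $M$ is a factor. It contains $L(\mathbb F_\infty)$, so it is not amenable.

Let $x=(x_n)\in M^\omega$ commute with $M_\omega$, with $\|x_n\|\le1$ and $E_M(x)=0$. We must show that $x=0$. Take a $\|\cdot\|_2$-dense sequence $(a_i)$ in the unit ball of $M$, and put $\ell(u)=\sum_i2^{-i}\|ua_iu^*-a_i\|_2^2$. Given $\varepsilon>0$, there is $\delta>0$ such that, for $\omega$-almost all $n$,
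$$\|ux_nu^*-x_n\|_2\le\varepsilon\quad\text{for all }u\in\mathcal U(M)\text{ with }\ell(u)\le\delta.$$
Otherwise a diagonal choice of unitaries would give an element of $M_\omega$ not commuting with $x$.

By (5.2), we can fix $k$ and $r$ so that $\mathbb E\,\ell(u_g)<\varepsilon\delta$ for all large $m$. Then $\mathbb P(\ell(u_g)>\delta)\le\varepsilon$. Averaging and letting $m\to\infty$, we get $\|T_{k,r}x_n-x_n\|_2\le3\varepsilon$ for $\omega$-almost all $n$. But $x_n\to0$ weakly along $\omega$, and $T_{k,r}$ is compact. Hence $\|x\|_2\le3\varepsilon$, and so $x=0$.

If $M_\omega$ were abelian, it would lie in its own relative commutant $M$, so it would be trivial. That commutant would then be all of $M^\omega$, a contradiction. Thus $M$ is McDuff. If a II₁ subfactor $N$ had spectral gap, then $M_\omega\subset(N'\cap M)^\omega$ would commute with $N^\omega$, which is not contained in $M$. □

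## References

[AP] C. Anantharaman, S. Popa: *An introduction to II₁ factors*, book manuscript, UCLA.

[Ch26] Q. Chen: *Gauging the categorical Connes' $\tilde\chi(M)$*, arXiv:2604.21833.

[CJP24] Q. Chen, C. Jones, D. Penneys: *A categorical Connes' $\chi(M)$*, Math. Ann. **389** (2024); arXiv:2111.06378.

[C74] A. Connes: *Almost periodic states and factors of type III₁*, J. Funct. Anal. **16** (1974), 415–445.

[C75] A. Connes: *Sur la classification des facteurs de type II*, C. R. Acad. Sci. Paris **281** (1975), 13–15.

[C76] A. Connes: *Classification of injective factors*, Ann. of Math. **104** (1976), 73–115.

[CS78] A. Connes, E. Størmer: *Homogeneity of the state space of factors of type III₁*, J. Funct. Anal. **28** (1978), 187–196.

[DX06] C. Dong, F. Xu: *Conformal nets associated with lattices and their orbifolds*, Adv. Math. **206** (2006), 279–306.

[DH11] C. Douglas, A. Henriques: *Topological modular forms and conformal nets*, arXiv:1103.4187.

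[F22] R. Fan: *From entanglement generated dynamics to the gravitational anomaly and chiral central charge*, arXiv:2206.02823.

[FGL06] J. Fang, L. Ge, W. Li: *Central sequence algebras of von Neumann algebras*, Taiwanese J. Math. **10** (2006), 187–200.

[FH05] C. Fewster, S. Hollands: *Quantum energy inequalities in two-dimensional conformal field theory*, Rev. Math. Phys. **17** (2005), 577–612.

[GF93] F. Gabbiani, J. Fröhlich: *Operator algebras and conformal field theory*, Comm. Math. Phys. **155** (1993), 569–640.

[H87] U. Haagerup: *Connes' bicentralizer problem and uniqueness of the injective factor of type III₁*, Acta Math. **158** (1987), 95–148.

[HOW21] S. Hellerman, D. Orlando, M. Watanabe: *Quantum information theory of the gravitational anomaly*, arXiv:2101.03320.

[HMV19] C. Houdayer, A. Marrakchi, P. Verraedt: *Fullness and Connes' τ invariant of type III tensor product factors*, J. Math. Pures Appl. **121** (2019); arXiv:1611.07914.

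[J80] V. F. R. Jones: *A II₁ factor anti-isomorphic to itself but without involutory antiautomorphisms*, Math. Scand. **46** (1980), 103–117.

[JST26] C. Jones, N. Sopenko, R. Thorngren: *Quantum cellular automata and invertible phases of matter*, arXiv:2608.26456.

[KLM01] Y. Kawahigashi, R. Longo, M. Müger: *Multi-interval subfactors and modularity of representations in conformal field theory*, Comm. Math. Phys. **219** (2001), 631–669.

[KST92] Y. Kawahigashi, C. Sutherland, M. Takesaki: *The structure of the automorphism group of an injective factor and the cocycle conjugacy of discrete abelian group actions*, Acta Math. **169** (1992), 105–130.

[LX04] R. Longo, F. Xu: *Topological sectors and a dichotomy in conformal field theory*, Comm. Math. Phys. **251** (2004), 321–364.

[P94] S. Popa: *Approximate innerness and central freeness for subfactors: a classification result*, in "Subfactors", World Scientific, 1994.

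[P10] S. Popa: *On spectral gap rigidity and Connes invariant $\chi(M)$*, Proc. Amer. Math. Soc. **138** (2010), 3531–3539.

[P14] S. Popa: *Independence properties in subalgebras of ultraproduct II₁ factors*, J. Funct. Anal. **266** (2014), 5818–5846.

[S25] N. Sopenko: *Reflection positivity and a refined index for 2d invertible phases*, arXiv:2509.01711.

[VDN92] D. Voiculescu, K. Dykema, A. Nica: *Free random variables*, CRM Monograph Series **1**, Amer. Math. Soc., 1992.
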